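\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\Arr}{\mathcal A}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
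\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title{\bf Weak solutions of ideal MHD with almost half a derivative\\ which change their magnetic helicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct weak solutions of the three-dimensional ideal magneto-hydrodynamic (MHD) equations which are continuous in time with values in $H^\beta$ for every $\beta<1/2$, and whose magnetic helicity varies in time. This range is optimal, and it replaces the very small exponent obtained by Beekie, Buckmaster and Vicol. Any two smooth states can be joined by such a solution. The proof is a convex integration scheme with piecewise constant building blocks, which confines the error to thin moving layers and to small boxes that are active at different times.
\end{abstract}

\section{Introduction}
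This paper is about the equations of incompressible \emph{ideal} magneto-hydrodynamics,
\begin{subequations}\label{mhd}
\begin{align}
&\partial_t u+\dv(u\otimes u-B\otimes B)+\nabla p=0,\\
&\partial_t B+\curl(B\times u)=0,\\
&\dv u=\dv B=0,
\end{align}
\end{subequations}
on the torus $\T^3=\R^3/2\pi\Z^3$. The unknowns are the velocity $u$, the magnetic field $B$ and the total pressure $p$ of an inviscid, perfectly conducting fluid.

\subsection{Conserved quantities}
The averages of $u$ and $B$ do not change in time, and we take them to be zero. Smooth solutions have three quadratic invariants: the \emph{total energy}, the \emph{cross helicity} and the \emph{magnetic helicity},
\[
\EE=\frac12\int_{\T^3}|u|^2+|B|^2\,dx,\qquad
\HH_{\omega,B}=\int_{\T^3}u\cdot B\,dx,\qquad
\HH_{B,B}=\int_{\T^3}A\cdot B\,dx,
\]
where $A=\curl(-\Delta)^{-1}B$. The first two live at the level of $L^2$. The third is a bounded quadratic form on $H^{-1/2}$, and it survives at much lower regularity.

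\subsection{Weak solutions and threshold exponents}
We use the notion of solution from \cite{BBV}.

\begin{definition}[\bf Weak solution]\label{def:weak}
A pair $(u,B)\in C([0,1];L^2(\T^3))$ is a weak solution of \eqref{mhd} if both fields are divergence free with zero mean at each time, and the first two equations hold when tested against divergence free fields in $C_c^\infty((0,1)\times\T^3)$.
\end{definition}

For each invariant one may ask how much regularity forces a weak solution to conserve it. On the rigid side, Caflisch, Klapper and Steele \cite{CKS} showed that $\EE$ and $\HH_{\omega,B}$ are conserved above the Onsager exponent $1/3$. Kang and Lee \cite{KL} showed that $\HH_{B,B}$ is conserved as soon as $u,B\in L^3_{t,x}$. Since $H^{1/2}\subset L^3$, every weak solution in $C_tH^{1/2}_x$ has constant magnetic helicity (see Appendix~\ref{app:cons}).

For the first two invariants the flexible side is now understood in H\"older spaces. After the bounded solutions of Faraco, Lindberg and Sz\'ekelyhidi \cite{FLS1,FLS2} and the H\"older continuous ones of Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}, Giardi and Sz\'ekelyhidi \cite{GS1,GS2} reached every exponent below $1/3$. All these solutions are bounded, so they conserve $\HH_{B,B}$.

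For the magnetic helicity there are two main results. Beekie, Buckmaster and Vicol \cite{BBV} constructed weak solutions in $C_tH^\beta_x$ with non-constant $\HH_{B,B}$, for some $\beta>0$. The parameters listed in their paper give $\beta<10^{-9}$, and they raised the problem of a substantial increase towards $1/2$. Related intermittent schemes appear in \cite{LZZ,MY}. Faraco, Lindberg and Sz\'ekelyhidi \cite{FLS2} then obtained non-conservation in $L^\infty_tL^{3,\infty}_x$. This settles the question on the Lebesgue scale, but gives no positive differentiability and no strong continuity in time. As far as we know, the Sobolev problem has remained open for all but very small $\beta$.

\subsection{Taylor's conjecture}
Taylor \cite{Taylor} predicted that magnetic helicity is nearly conserved when the resistivity is small. Faraco and Lindberg \cite{FL} proved a precise form of this: weak-$*$ limits in $L^\infty_tL^2_x$ of Leray--Hopf solutions of viscous and resistive MHD, as both coefficients tend to zero, have constant magnetic helicity. Solutions with varying $\HH_{B,B}$ are therefore not such limits. Our result shows that no $H^\beta$ bound with $\beta<1/2$ can take the place of the approximation in their theorem.

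\subsection{Results and new ideas}

\begin{theorem}[\bf Main result]\label{thm:main}
Let $\bar u,\bar B\in C^\infty([0,1]\times\T^3;\R^3)$ be any fields which are divergence free and have zero mean at each time, and let $\eps>0$. There is a weak solution
\[
(u,B)\in\bigcap_{\beta<1/2}C([0,1];H^\beta(\T^3))
\]
of \eqref{mhd} which coincides with $(\bar u,\bar B)$ at $t=0$ and at $t=1$, and satisfies
\begin{equation}\label{close}
\sup_{0\le t\le1}\norm{(u,B)(t)-(\bar u,\bar B)(t)}_{H^{-1/2}}\le\eps .
\end{equation}
In particular, there is a weak solution in this class for which $\EE$, $\HH_{\omega,B}$ and $\HH_{B,B}$ all vanish at $t=0$ and all equal $(2\pi)^3$ at $t=1$.
\end{theorem}

Together with \cite{KL}, this determines the threshold: \emph{all weak solutions in $C_tH^\beta_x$ conserve magnetic helicity if and only if $\beta\ge1/2$.} The solutions lie in $C_tL^r_x$ for all $r<3$, and every smooth initial datum launches infinitely many of them. Their magnetic helicity can approximate any continuous function of time, and there are examples with compact support in space-time (Remark~\ref{rem:more}). We do not claim the endpoint bound $L^\infty_tL^{3,\infty}_x$ of \cite{FLS2}, nor an energy inequality.

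For the Euler equations, $C_tH^{1/2-}_x$ was reached by Buckmaster, Masmoudi, Novack and Vicol \cite{BMNV} (see also \cite{NV}) with an elaborate Nash iteration. We do not use those results or that method. Our approximate solutions are constant on polytopes in space-time whose faces move with finite speed, so they lie in $C_tH^\beta_x$ for all $\beta<1/2$. An error of amplitude $\mu$ left on a box of side $\ell$ is given the weight $\mu^2\ell^{3-2\beta}$, which is the squared $H^\beta$ norm of a correction at that scale. One step of the scheme turns a constant state into an exact solution outside a family of boxes whose total weight, at each time, is at most half the original one. Two ideas make this possible.

The first deals with $E\cdot B$, where $E$ is the electric field. This quantity drives the change of magnetic helicity, and bounded oscillations cannot remove it. We sweep all of it into $\lambda^4$ boxes of side $\lambda^{-2}$, duration $\lambda^{-4}$ and amplitude $\lambda^2$, placed so that at most twelve are present at any time. Their weight is of order $\lambda^{4\beta-2}$. The second idea deals with states for which $E\cdot B=0$. Four successive shear flows turn such a state into an exact one. We cut off each shear flow with a quadratic box spline, which keeps everything piecewise constant. At frequency $N$ the error then lies in a layer of weight $N^{2\beta-1}$. Both weights are small precisely when $\beta<1/2$. Since each frequency is chosen after the previous one, the number of shear flows costs no regularity.

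Several ingredients come from earlier work. The formulation as a linear system with a pointwise constraint follows De Lellis and Sz\'ekelyhidi \cite{DLS}. Piecewise constant states, the Faraday two-form, and the plan of first restoring $E\cdot B=0$ by concentration are taken from \cite{FLS1,FLS2}. Our concentrating map is a relative of the maps with singular distributional Jacobian in \cite{Muller}. Concentration in time and asynchronous building blocks were used in \cite{CL,BCK}. R\"uland, Zillinger and Zwicknagl \cite{RZZ} obtained fractional Sobolev regularity for piecewise affine convex integration in elasticity from quantitative coverings. The facts about box splines are classical \cite{dBHR}, and we include their proofs.

\section{Outline of the paper}
We write $y=(t,x)\in\R^4$, and $P(t)=\{x:(t,x)\in P\}$ for the time slices of a set $P$. A \emph{state} is a quadruple $z=(u,B,S,E)$, with $u,B,E\in\R^3$ and $S$ a symmetric $3\times3$ matrix. We relax \eqref{mhd} to the linear system
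\begin{equation}\label{lin}
\partial_tu+\dv S=0,\qquad \partial_tB+\curl E=0,\qquad \dv u=\dv B=0 .
\end{equation}
The \emph{Reynolds stress} and the \emph{electric defect} of a state are
\[
R(z)=S-u\otimes u+B\otimes B,\qquad e(z)=E-B\times u .
\]
Let $K=\{z:R(z)=0,\ e(z)=0\}$. A solution of \eqref{lin} with values in $K$ solves \eqref{mhd} with $p=0$. We also put
\[
z^\flat=(u,B),\qquad [z]=\max\{|u|,|B|,|S|^{1/2},|E|^{1/2}\},\qquad D_\mu z=(\mu u,\mu B,\mu^2S,\mu^2E).
\]
A \emph{perturbation in} an open set $P$ is a distributional solution $\tilde z\in L^1(\R^4)$ of \eqref{lin} on $\R^4$ which vanishes a.e.\ outside $P$. We denote by $X^\beta$ the space of bounded continuous maps $\R\to H^\beta(\R^3)$, with the supremum norm. From now on $\beta\in[0,1/2)$.

Our reference domain is a slanted cube, none of whose faces lies in a time slice:
\[
Q=\{\rho>0\},\qquad \rho=1-\max_{0\le i\le3}|\xi_i|,\qquad (\xi_0,\xi_1,\xi_2,\xi_3)=(t+\tfrac12x_1,\,x_1,\,x_2,\,x_3).
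\]
Note that $|t|<3/2$ on $Q$. A \emph{box} of \emph{size} $\ell>0$ and \emph{amplitude} $\mu\ge1$ is a set $TQ$, where
\[
T(t,x)=(t_0+\ell t/\mu,\ x_0+\ell x).
\]
If $\tilde z$ is a perturbation in $Q$, then $T_*\tilde z=D_\mu(\tilde z\circ T^{-1})$ is a perturbation in $TQ$. Moreover $D_\mu K=K$. Sizes and amplitudes multiply when two such maps are composed.

Let $\FF=\{Q_i=T_iQ\}$ be a countable family of disjoint boxes in $Q$, so that $\ell_i\le1$. Its \emph{weight} is
\begin{equation}\label{weight}
W_\beta(\FF)=\sup_{t\in\R}\ \sum_{i:\,Q_i(t)\ne\emptyset}\mu_i^2\,\ell_i^{3-2\beta},
\end{equation}
which is nondecreasing in $\beta$. We call $\FF$ \emph{admissible} if $W_\beta(\FF)<\infty$ for all $\beta<1/2$, and for each $\delta>0$ only finitely many $\ell_i$ exceed $\delta$. A field is \emph{adapted} to $\FF$ if on each $Q_i$ it equals a constant state $z_i$ with $[z_i]\le\mu_i$.

\begin{proposition}[\bf Main Iteration]\label{prop:main}
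Let $0<\gamma<1/2$. For every state $z$ with $[z]\le1$ there are a perturbation $\tilde z$ in $Q$ and an admissible family $\FF$ such that:
\begin{enumerate}[(i)]
\item $z+\tilde z$ is adapted to $\FF$, and lies in $K$ a.e.\ on the rest of $Q$;
\item $W_\gamma(\FF)\le1/2$;
\item $\norm{\tilde z}_{L^\infty}+\|\tilde z^\flat\|_{X^\beta}+W_\beta(\FF)\le C(\gamma,\beta)$ for every $\beta<1/2$, with constants independent of $z$.
\end{enumerate}
\end{proposition}

We prove Proposition~\ref{prop:main} in Sections~\ref{sec:cells}--\ref{sec:pert}, and deduce Theorem~\ref{thm:main} in Section~\ref{sec:final}. Constants may change from line to line. They are absolute unless a dependence is indicated. A \emph{partition} is always understood up to a null set.

\section{Cells and coverings}\label{sec:cells}
A hyperplane $\{n\cdot x=ct+c'\}$ with $|n|=1$ has \emph{speed} $|c|$. Thus every hyperplane other than a time slice has finite speed. For $m\ge1$, an \emph{$m$-cell} is a bounded nonempty intersection of at most $m$ open half-spaces whose boundaries have speed at most $m$. For example, $Q$ is an $8$-cell.

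\begin{lemma}[\bf Covering]\label{lem:cover}
Let $P\subset Q$ be an $m$-cell of diameter at most $r$.
\begin{enumerate}[(a)]
\item $\one_P\in X^\beta$, with norm at most $C(\beta)$.
\item For each $\mu\ge m$, there is a partition of $P$ into an admissible family of boxes of amplitude $\mu$, with $W_\beta\le C(\beta)\,m\mu^2r^{3-2\beta}$ for all $\beta<1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Each $P(t)$ is a convex subset of $[-1,1]^3$, so $|P(t)\triangle(P(t)+h)|\le C|h|$. This bounds $\one_{P(t)}$ in $H^\beta$ for every $\beta<1/2$. The set $P(t)\triangle P(t')$ lies in $m$ slabs of width $m|t-t'|$, which gives continuity in $L^2$. Interpolation proves (a).

For (b) we change the time variable to $\mu t$. The faces of $P$ now have speed at most $1$, its slices still have diameter at most $r$, and we need boxes of amplitude $1$. Consider the dyadic boxes
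\begin{equation}\label{grid}
\{y:\xi(y)\in2\ell(k+(0,1)^4)\},\qquad k\in\Z^4,
\end{equation}
with $\ell\in2^\Z$, and select the maximal ones contained in $P$. They partition $P$, their sizes are at most $r$, and there are finitely many of each size.

The dyadic parent of a selected box meets one of the hyperplanes $H$ bounding $P$. Suppose that the box has size $\ell$ and meets time $t$. Its projection to $\R^3$ is then a dyadic cube of side $2\ell$ which meets $P(t)$. Since $H$ has speed at most $1$, this cube lies within $C\ell$ of the plane $H(t)$. There are at most $Cm(r/\ell)^2$ such cubes, and each is the projection of at most two boxes of size $\ell$ meeting time $t$. Returning to the original time variable, we get
\[
W_\beta\le Cm\mu^2r^2\sum_{\ell\in2^\Z,\ \ell\le r}\ell^{1-2\beta}\le C(\beta)\,m\mu^2r^{3-2\beta}.\qedhere
\]
\end{proof}

\begin{lemma}[\bf Superposition]\label{lem:sum}
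Let $\FF=\{T_iQ\}$ be admissible. Let $f_i\in X^\beta$ vanish outside $Q$, with $\norm{f_i}_{X^\beta}\le1$. Then $f=\sum_i\mu_i\,f_i\circ T_i^{-1}$ belongs to $X^\beta$, and $\norm{f}_{X^\beta}^2\le C(\beta)W_\beta(\FF)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sum}]
We use the equivalent squared norm $\norm{g}_{L^2}^2+\iint|g(x)-g(x')|^2|x-x'|^{-3-2\beta}\,dx\,dx'$, without the second term if $\beta=0$. By continuity in time, at every $t$ the $i$-th summand vanishes a.e.\ outside $Q_i(t)$. By scaling, its squared norm is at most $C(\beta)\mu_i^2\ell_i^{3-2\beta}$. The sets $Q_i(t)$ are disjoint, so at most two summands contribute to a given pair $(x,x')$. Hence the squared norm of a finite sum is at most twice the sum of the squared norms. This gives the bound for finite sums.

If $\beta<\beta'<1/2$, the boxes with $\ell_i\le\delta$ have $\beta$-weight at most $\delta^{2(\beta'-\beta)}W_{\beta'}(\FF)$. There are only finitely many other boxes, so the series converges in $X^\beta$.
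\end{proof}

\section{Linear Algebra}\label{sec:algebra}
The three lemmas of this section are proved in Appendix~\ref{app:geom}. Define
\[
Z_4=\{z:E\cdot B=0\},\qquad Z_j=\{z:e(z)=0,\ \rank R(z)\le j\}\quad(0\le j\le3),
\]
so that $Z_0=K$. Given a state $z=(u,B,S,E)$ and $w,d\in\R^3$, set
\begin{equation}\label{zdot}
\dot z=\big(w,\ d,\ u\otimes w+w\otimes u-B\otimes d-d\otimes B,\ B\times w+d\times u\big).
\end{equation}

\begin{lemma}[\bf Geometric Lemma]\label{lem:geom}
Let $1\le j\le4$ and $z\in Z_j$ with $[z]\le m$. There are a unit vector $n$ and vectors $w,d$, with $B,w,d\perp n$ and $|w|+|d|\le C(m)$, such that both $z+\dot z$ and $z-\dot z$ lie in $Z_{j-1}$.
\end{lemma}

Next we need potentials for \eqref{lin}. For a symmetric matrix field $\Psi$, let $(\inc\Psi)_{ij}=\epsilon_{ikl}\epsilon_{jmn}\partial_k\partial_m\Psi_{ln}$. This field is symmetric and divergence free. For $\chi=(a,b,\Psi,c)$, with $a,b,c$ vector fields, define $\LL\chi=(u,B,S,E)$ by
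\begin{align*}
u&=\Delta a-\nabla\dv a, & S&=\inc\Psi-\partial_t\big(\nabla a+\nabla a^{\top}-2(\dv a)\Id\big),\\
B&=\Delta b-\nabla\dv b, & E&=\partial_t\curl b+\nabla\dv c .
\end{align*}
Then $\LL\chi$ always solves \eqref{lin}, and it is a fixed linear function of the space-time Hessian $D^2\chi$.

\begin{lemma}[\bf Potentials]\label{lem:pot}
Let $z$ be a smooth solution of \eqref{lin} on $[0,1]\times\T^3$ such that $u$ and $B$ have zero mean. Then $z=\LL\chi$ for some $\chi\in C^\infty([0,1]\times\R^3)$.
\end{lemma}

To get piecewise constant fields we use piecewise quadratic potentials. In the coordinates $(t,x_1,x_2,x_3)$, let
\begin{align*}
v_1&=(1,0,0,0), & v_2&=(1,1,0,0), & v_3&=(1,0,1,0),\\
v_4&=(1,0,0,1), & v_5&=(1,1,1,1), & v_6&=(1,-1,2,1).
\end{align*}
The \emph{box spline} $M$ is the convolution of the uniform probability measures on the six segments $[0,1]v_j$. Let $\Arr$ be the union of the hyperplanes $\{\nu\cdot y=k\}$, where $k\in\Z$ and $\nu$ is a primitive integer vector orthogonal to three of the $v_j$. With $\bar v=\frac12\sum_jv_j$, put
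\[
\mathcal S_hf(y)=\sum_{k\in\Z^4}f(h(k+\bar v))\,M(y/h-k).
\]

\begin{lemma}[\bf Box spline]\label{lem:spline}
The function $M$ belongs to $W^{2,\infty}(\R^4)$ and has compact support. Moreover:
\begin{enumerate}[(a)]
\item The components of $\R^4\setminus\Arr$ are $C$-cells of diameter at most $C$, and a ball of radius $r\ge1$ meets at most $Cr^4$ of them. For $k\in\Z^4$, the Hessian $D^2M(\cdot-k)$ is constant on each component.
\item The function $G=\frac14\sum_{k\in\Z^4}(-1)^{k_3}M(\cdot-k)$ depends only on $x_3$, and $G''=(-1)^{\lfloor x_3\rfloor}$.
\item If $D^2f\in L^\infty(\R^4)$, then $\norm{D^i(f-\mathcal S_hf)}_{L^\infty}\le Ch^{2-i}\norm{D^2f}_{L^\infty}$ for $i=0,1,2$.
\end{enumerate}
\end{lemma}

\section{Constructing the Perturbation}\label{sec:pert}

\subsection{Concentration of $E\cdot B$}
We start with a map which expands a small box onto $Q$ and flattens everything around it.

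\begin{lemma}[\bf Collapsing map]\label{lem:collapse}
Let $\lambda\ge3$ and $0\le s\le1/4$. Put $\Gamma(t,x)=(\lambda^3(t-s),\lambda x)$ and $Q'=\Gamma^{-1}Q$. Then $Q'\subset Q$, and there is a continuous map $\Phi_s:\overline Q\to\overline Q$ such that
\[
\Phi_s(y)=y\ \text{ on }\partial Q,\qquad \Phi_s=\Gamma\ \text{ on }Q',\qquad \Phi_s(Q\setminus Q')\subset\partial Q .
\]
There are finitely many hyperplanes of finite speed which cut $Q$ into pieces on which $\Phi_s$ is affine.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:collapse}]
Let $\zeta_i=\xi_i\circ\Gamma$. Thus $\zeta_0=\lambda^3(t-s)+\lambda x_1/2$, and $\zeta_i=\lambda x_i$ for $i\ge1$. On the face of $Q$ where $\pm\xi_i=1$, we have $\pm\zeta_i>1$. This is clear for $i\ge1$. For $i=0$ we have $\pm t\ge1/2$ on that face, so $\pm\zeta_0\ge\lambda^3/4-\lambda/2>1$. By compactness there is $\delta\in(0,1)$ such that
\begin{equation}\label{faces}
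\pm\zeta_i>1\quad\text{on }\overline Q\cap\{\pm\xi_i\ge1-\delta\}.
\end{equation}
The connected set $Q'=\{\max_i|\zeta_i|<1\}$ contains the point $(s,0)\in Q$ and avoids $\{0\le\rho\le\delta\}$. Hence $Q'\subset\{\rho>\delta\}$.

Write $\langle r\rangle_a^b=\max\{a,\min\{r,b\}\}$. For a large $\kappa\ge2/\delta$, define $\Phi_s$ by
\[
\xi_i\circ\Phi_s=\Big\langle\,\langle\zeta_i\rangle_{-1}^{1}\,\Big\rangle_{\xi_i-\kappa\rho}^{\xi_i+\kappa\rho},\qquad 0\le i\le3 .
\]
This number lies between $\xi_i$ and $\langle\zeta_i\rangle_{-1}^1$, so $\Phi_s$ maps into $\overline Q$. It equals $\xi_i$ where $\rho=0$. Where $\rho\ge\delta$, the outer truncation has no effect. So in that region $\Phi_s=\Gamma$ on $Q'$, and $\Phi_s\in\partial Q$ off $Q'$. Where $\rho<\delta$, choose $i$ and a sign with $\pm\xi_i=1-\rho$. By \eqref{faces}, $\langle\zeta_i\rangle_{-1}^1=\pm1$. This value is within $\rho\le\kappa\rho$ of $\xi_i$, so $\xi_i\circ\Phi_s=\pm1$ and again $\Phi_s\in\partial Q$.

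Finally, $\xi_i\circ\Phi_s$ is obtained by taking maxima and minima of the affine functions
\[
\pm1,\qquad \zeta_i,\qquad \xi_i+\sigma\kappa(1+\sigma'\xi_j)\quad(0\le j\le3,\ \sigma,\sigma'=\pm1).
\]
It is therefore affine away from the hyperplanes on which two of them agree. Their spatial gradients are $0$, $\lambda\nabla_x\xi_i$ and $\nabla_x\xi_i+\sigma\sigma'\kappa\nabla_x\xi_j$. The eight vectors $\pm\nabla_x\xi_j$ are distinct and nonzero. So for $\kappa$ large, two functions in the list with the same spatial gradient differ by a constant. Hence none of these hyperplanes is a time slice.
\end{proof}

\begin{lemma}[\bf Concentration]\label{lem:conc}
Let $\lambda\ge3$ be an integer. There are $m=m(\lambda)$ and a partition of $Q$ into at most $m$ many $m$-cells with the following properties. Among the cells are $\lambda^4$ boxes, which form a family $\FF$ with
\begin{equation}\label{concweight}
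W_\beta(\FF)\le12\lambda^{4\beta-2}.
\end{equation}
Every state $z$ with $[z]\le1$ has a perturbation $\tilde z$ in $Q$ such that $z+\tilde z$ is adapted to $\FF$ and is constant on each cell, with $[z+\tilde z]\le m$. On the cells not in $\FF$, this constant lies in $Z_4$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
Divide $Q$ into $\lambda^4$ equal boxes $y_k+\lambda^{-1}Q$. Their centres $y_k=(t_k,x^k)$ have $\xi(y_k)\in\lambda^{-1}\Z^4$, so $t_k\in(2\lambda)^{-1}\Z$. The points $x^k$ take $\lambda^3$ different values, which we number from $0$ to $\lambda^3-1$. Let $r_k$ be the number of $x^k$, and put $s_k=r_k/(4\lambda^3)$. Define
\[
\Phi(y)=y_k+\lambda^{-1}\Phi_{s_k}(\lambda(y-y_k))\quad\text{on }y_k+\lambda^{-1}\overline Q,
\]
and $\Phi(y)=y$ outside $Q$. This map is Lipschitz on $\R^4$.

By Lemma~\ref{lem:collapse}, each $y_k+\lambda^{-1}Q$ contains a box of size $\lambda^{-2}$ and amplitude $\lambda^2$, centred at time $t_k+r_k/(4\lambda^4)$, on which $D\Phi=\mathrm{diag}(\lambda^3,\lambda,\lambda,\lambda)$. These boxes form $\FF$. The rest of $Q$ splits into finitely many cells. On each of them $\Phi$ is affine and its image has empty interior, so $\det D\Phi=0$.

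The central times of the boxes are distinct elements of $(4\lambda^4)^{-1}\Z$. Indeed, the central time modulo $(2\lambda)^{-1}$ determines $r_k$, and then $x^k$ and $t_k$ are determined. Each box occupies an open time interval of length $3\lambda^{-4}$ around its central time. So at most $12$ boxes meet any time slice, and $W_\beta(\FF)\le12\lambda^4\lambda^{-2(3-2\beta)}$. This is \eqref{concweight}.

Now identify a pair $(B,E)$ with the two-form
\[
F=B_1\,dx_2\wedge dx_3+B_2\,dx_3\wedge dx_1+B_3\,dx_1\wedge dx_2+\sum_iE_i\,dx_i\wedge dt .
\]
The equations for $(B,E)$ in \eqref{lin} say that $dF=0$, and $F\wedge F=2(E\cdot B)\,dx_1\wedge dx_2\wedge dx_3\wedge dt$. We obtain $z+\tilde z$ from $z$ by keeping $u$ and $S$, and replacing the constant form $F$ by $\Phi^*F$. This form is closed in the sense of distributions, as one sees by mollifying $\Phi$, and it equals $F$ outside $Q$. So $\tilde z$ is a perturbation in $Q$. It is constant on each cell and bounded by $C(\lambda)$. On the boxes of $\FF$ the new state is $(u,\lambda^2B,S,\lambda^4E)$, and hence $[z+\tilde z]\le\lambda^2$ there. On the other cells $\Phi^*F\wedge\Phi^*F=(\det D\Phi)\,F\wedge F=0$, so the new state lies in $Z_4$.
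\end{proof}

\subsection{Piecewise constant shear flows}
The next lemma realizes the splitting of Lemma~\ref{lem:geom} inside a cell. It is essential that $m'$ does not depend on the frequency $N$.

\begin{lemma}[\bf Localized shear flow]\label{lem:shear}
For every $m\ge1$ there is $m'$ with the following property. Let $P\subset Q$ be an $m$-cell and let $[z]\le m$. Let $n$ be a unit vector, and assume $B,w,d\perp n$ and $|w|+|d|\le m$. For every $N\ge1$ there are a perturbation $\tilde z$ in $P$ and a partition of $P$ into at most $m'N^4$ many $m'$-cells of diameter at most $m'/N$, such that:
\begin{enumerate}[(a)]
\item on each cell $z+\tilde z$ is constant, with $[z+\tilde z]\le m'$;
\item this constant is $z+\dot z$ or $z-\dot z$, except on certain \emph{exceptional} cells;
\item at most $m'N^2$ exceptional cells meet any given time slice.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:shear}]
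In this proof constants may depend on $m$. Put $\Sigma=-B\otimes d-d\otimes B$. Then $\Sigma n=0$, and $B\times w$ is parallel to $n$. Let $J$ be the matrix of $v\mapsto n\times v$, so that $JJ^\top=\Id-n\otimes n$. Set
\[
\chi_0=(w,\ d,\ J^\top\Sigma J,\ B\times w).
\]
For a constant matrix $\Psi$ and a function $\phi$ of one variable, $\inc(\phi(n\cdot x)\Psi)=\phi''J\Psi J^\top$. It follows that
\begin{equation}\label{plane}
\LL\big(\phi(n\cdot x)\chi_0\big)=\phi''(n\cdot x)\,(w,d,\Sigma,B\times w).
\end{equation}

We also use Galilean invariance. With $u$ the constant velocity of $z$, define the linear map
\[
\mathcal G(u',B',S',E')=(u',\ B',\ S'+u\otimes u'+u'\otimes u,\ E'+B'\times u).
\]
For divergence free $u'$ and $B'$ we have $\dv(u\otimes u'+u'\otimes u)=u\cdot\nabla u'$ and $\curl(B'\times u)=u\cdot\nabla B'$. Hence, if $z'$ solves \eqref{lin}, so does $\mathcal Gz'(t,x-tu)$. By \eqref{zdot}, $\mathcal G(w,d,\Sigma,B\times w)=\dot z$.

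Choose a rotation $O$ with $Oe_3=n$, and let $Y(t,x)=N(t,O^\top(x-tu))$. Let $I$ be the set of $k\in\Z^4$ with $Y^{-1}(k+\supp M)\subset P$. Define
\[
g(t,x)=\frac1{4N^2}\sum_{k\in I}(-1)^{k_3}M\big(N(t,O^\top x)-k\big),\qquad
\tilde z(t,x)=\mathcal G\,\big(\LL(g\chi_0)\big)(t,x-tu).
\]
Then $\tilde z$ is a perturbation in $P$. The translates of $M$ have bounded overlap, so $|\tilde z|\le C$. By Lemma~\ref{lem:spline}(a), $\tilde z$ is constant on each component of $\R^4\setminus Y^{-1}\Arr$. These components are $C$-cells of diameter at most $C/N$. Their intersections with $P$ give the required partition, and (a) holds.

Each set $Y^{-1}(k+\supp M)$ has diameter at most $C_0/N$. Call a cell exceptional if it comes within $2C_0/N$ of $\partial P$. On any other cell the restriction to $k\in I$ has no effect, so there $g(t,x-tu)=N^{-2}G(Nn\cdot(x-tu))$. By Lemma~\ref{lem:spline}(b) and \eqref{plane}, $\tilde z=\pm\dot z$ on such a cell. This proves (b).

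Suppose that an exceptional cell contains $(t,x)$. This point is within $C/N$ of a hyperplane $H$ bounding $P$. As $H$ has speed at most $m$, the point $x\in[-1,1]^3$ is within $C/N$ of the plane $H(t)$. For fixed $t$, all such points $(t,x)$ are covered by $CN^2$ balls of radius $1/N$. Each ball meets at most $C$ cells, which proves (c).
\end{proof}

\subsection{Verification of the inductive estimates}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We prove the following statement for $j=4,3,2,1,0$ in turn, with a number $m_j$ depending only on $\gamma$. There are a perturbation $\tilde z$ in $Q$, a partition of $Q$ into at most $m_j$ many $m_j$-cells, and an admissible family $\FF$, such that:
\begin{itemize}
\item $z+\tilde z$ is adapted to $\FF$ and is constant on each cell, with $[z+\tilde z]\le m_j$;
\item each cell is either partitioned by boxes of $\FF$, or is \emph{good}, meaning that it meets no box of $\FF$ and its constant lies in $Z_j$;
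\item $W_\gamma(\FF)\le(5-j)/10$, and $W_\beta(\FF)\le C(\gamma,\beta)$ for all $\beta<1/2$.
\end{itemize}
For $j=4$ this is Lemma~\ref{lem:conc}, with $\lambda$ so large that $12\lambda^{4\gamma-2}\le1/10$.

Assume the statement for some $j\ge1$. In each good cell, apply Lemma~\ref{lem:geom} to the constant state of that cell, and then add the perturbation of Lemma~\ref{lem:shear}. We use the same $N$ in all good cells, and we may take $m'$ to depend only on $m_j$. The new non-exceptional cells carry states in $Z_{j-1}$, and they are the new good cells. Partition each exceptional cell by Lemma~\ref{lem:cover}(b) with $\mu=m'$, and add these boxes to $\FF$. The family remains admissible and the new field is adapted to it. The $\beta$-weight increases by at most
\[
m_j\cdot m'N^2\cdot C(\beta)(m')^3\Big(\frac{m'}N\Big)^{3-2\beta}\le C(m_j,\beta)\,N^{2\beta-1}.
\]
Since $\gamma<1/2$, we can fix $N$, depending only on $\gamma$, so that this is at most $1/10$ for $\beta=\gamma$. The number of cells is then bounded in terms of $\gamma$. This proves the statement for $j-1$.

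For $j=0$ we obtain (i), (ii) and the bound on $W_\beta$, because $Z_0=K$. The perturbation is a sum of at most $m_0$ indicator functions of cells, with coefficients bounded in terms of $m_0$. So the rest of (iii) follows from Lemma~\ref{lem:cover}(a).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}
We first construct exact solutions in $Q$ from constant states, and then from smooth ones. The theorem follows by tiling space-time with small copies of $Q$.

\subsection{Constant states}

\begin{proposition}\label{prop:const}
Every state $z$ with $[z]\le1$ has a perturbation $\tilde z$ in $Q$ such that $z+\tilde z\in K$ a.e.\ in $Q$, and $\norm{\tilde z}_{L^1}+\|\tilde z^\flat\|_{X^\beta}\le C(\beta)$ for every $\beta<1/2$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:const}]
Let $C(\gamma,\beta)$ be the constants of Proposition~\ref{prop:main}. Fix a nondecreasing sequence $\gamma_q\to1/2$ in $(0,1/2)$ such that
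\begin{equation}\label{slow}
C(\gamma_q,\gamma_q)\le C\,2^{q/4}\qquad(q\ge0).
\end{equation}
To find one, take any sequence increasing to $1/2$ and repeat each term often enough.

Let $z_0=z$ and $\FF_0=\{Q\}$. Suppose that $z_q$ is adapted to an admissible family $\FF_q=\{T_iQ\}$, with values $z_{q,i}$, and lies in $K$ a.e.\ on the rest of $Q$. Apply Proposition~\ref{prop:main} with $\gamma=\gamma_q$ to each state $D_{1/\mu_i}z_{q,i}$. This gives perturbations $\tilde z_i$ and families $\FF_i'$. Set
\[
z_{q+1}=z_q+\sum_i(T_i)_*\tilde z_i,\qquad \FF_{q+1}=\bigcup_iT_i\FF'_i .
\]
Then $z_{q+1}$ is adapted to $\FF_{q+1}$ and lies in $K$ a.e.\ on the rest of $Q$. From \eqref{weight},
\[
W_\beta(\FF_{q+1})\le W_\beta(\FF_q)\,\sup_iW_\beta(\FF'_i).
\]
The last factor is always at most $C(\gamma_q,\beta)$, and it is at most $1/2$ once $\gamma_q\ge\beta$. Since sizes multiply, only finitely many boxes of $\FF_{q+1}$ have size above any given $\delta>0$. So $\FF_{q+1}$ is admissible, and for all $q$,
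\[
W_\beta(\FF_q)\le C(\beta)\,2^{-q}.
\]

The slices of $T_iQ$ have volume at most $8\ell_i^3$. Together with \eqref{slow} this gives
\[
\norm{z_{q+1}-z_q}_{L^1}\le C\,2^{q/4}\,W_0(\FF_q)\le C\,2^{-3q/4}.
\]
In particular $z_{q+1}-z_q$ is a perturbation in $Q$. When $\gamma_q\ge\beta$, Lemma~\ref{lem:sum} and \eqref{slow} give
\[
\|z_{q+1}^\flat-z_q^\flat\|_{X^\beta}\le C(\beta)\,2^{q/4}\,W_\beta(\FF_q)^{1/2}\le C(\beta)\,2^{-q/4}.
\]
For the finitely many remaining $q$, the same lemma bounds the increment by $C(\beta)$. Therefore $z_q-z$ converges to a perturbation $\tilde z$ with the stated bounds. Outside the boxes of $\FF_q$ we have $z+\tilde z=z_q\in K$ a.e.\ in $Q$. These boxes have total measure at most $24W_0(\FF_q)$, which tends to zero.
\end{proof}

\subsection{Smooth states}

\begin{proposition}\label{prop:smooth}
Let $\chi\in C^\infty(\R^4)$ with $\norm{D^2\chi}_{L^\infty}\le\Lambda$. There is a perturbation $\tilde z$ in $Q$ such that $\LL\chi+\tilde z\in K$ a.e.\ in $Q$, $\tilde z^\flat\in X^\beta$ for every $\beta<1/2$, and $\|\tilde z^\flat\|_{X^0}\le C(\Lambda)$.
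\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
We first make the field piecewise constant in $Q$, using splines which become finer towards $\partial Q$. Let $h_j=2^{-j^2}$ for $j\ge0$. For $j\ge1$ choose smooth $\eta_j$ with $\eta_j=1$ outside $Q$, $\eta_j=0$ on $\{\rho\ge h_j\}$, and $|D^i\eta_j|\le Ch_j^{-i}$ for $i\le2$. Starting from $f_0=\chi_0=\chi$, define
\[
g_j=\mathcal S_{h_j}f_{j-1},\qquad f_j=\eta_j(f_{j-1}-g_j),\qquad \chi_j=g_1+\dots+g_j+f_j .
\]
Lemma~\ref{lem:spline}(c) and the Leibniz rule give $\norm{D^2f_j}_{L^\infty}+\norm{D^2g_j}_{L^\infty}\le\Lambda C^j$. The difference $\chi_j-\chi_{j-1}=(1-\eta_j)(g_j-f_{j-1})$ vanishes outside $Q$.

The value $\mathcal S_hf(y)$ depends only on $f$ within distance $Ch$ of $y$. So there is $C_1\ge1$ such that, on $U_j=\{\rho>C_1h_j\}$, we have $f_i=0$ for $i\ge j$ and $g_i=0$ for $i>j$. Here $U_0=\emptyset$. Consequently
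\[
\chi_i=g_1+\dots+g_j\quad\text{on }U_j,\qquad i\ge j\ge1 .
\]
In particular, $\chi_j-\chi_{j-1}$ vanishes outside $Q\setminus U_{j-1}$, a set of measure at most $Ch_{j-1}$. The series $z'=\sum_{j\ge1}\LL(\chi_j-\chi_{j-1})$ therefore converges in $L^1$, and defines a perturbation in $Q$.

On $U_j$ we have $\LL\chi+z'=\LL(g_1+\dots+g_j)$. This field is bounded by $\Lambda C^j$. It is constant on the components of $\R^4\setminus h_j\Arr$, because $h_i\Arr\subset h_j\Arr$ for $i\le j$. Cut $U_j\setminus U_{j-1}$ along $h_j\Arr$ and along the eight hyperplanes bounding $U_{j-1}$. We obtain finitely many $C$-cells of diameter at most $Ch_j$. Each time slice of $Q\setminus U_{j-1}$ lies in eight slabs of width $Ch_{j-1}$, so it meets at most $Ch_{j-1}h_j^{-3}$ of these cells. Partition them by Lemma~\ref{lem:cover}(b), with amplitude $C(\Lambda)C^j$. Doing this for every $j$ gives a partition $\FF=\{T_iQ\}$ of $Q$, to which $\LL\chi+z'$ is adapted. It is admissible, since $h_j\to0$ and
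\[
W_\beta(\FF)\le C(\Lambda,\beta)\sum_{j\ge1}C^jh_{j-1}h_j^{-2\beta}
=C(\Lambda,\beta)\sum_{j\ge1}C^j\,2^{-(j-1)^2+2\beta j^2}\le C(\Lambda,\beta).
\]

Let $D_{\mu_i}z_i$ be the value of $\LL\chi+z'$ on $T_iQ$, so that $[z_i]\le1$. Let $\tilde z_i$ be the perturbation of $z_i$ from Proposition~\ref{prop:const}, and set $\tilde z=z'+\sum_i(T_i)_*\tilde z_i$. The series converges in $L^1$, because $\|(T_i)_*\tilde z_i\|_{L^1}\le C\mu_i^2|T_iQ|$ and $\sum_i\mu_i^2|T_iQ|\le24W_0(\FF)$. So $\tilde z$ is a perturbation in $Q$, and $\LL\chi+\tilde z\in K$ a.e.\ in $Q$. Finally,
\[
\tilde z^\flat=\sum_i\mu_i\,\big(\one_Qz_i^\flat+\tilde z_i^\flat\big)\circ T_i^{-1}-\one_Q(\LL\chi)^\flat .
\]
By Lemmas~\ref{lem:cover}(a) and~\ref{lem:sum}, and since $\LL\chi$ is smooth, both terms lie in $X^\beta$. Their $X^0$ norms are at most $C(\Lambda)$.
\end{proof}

\subsection{Conclusion of the proof}
We use one classical fact. Smooth divergence free data on $\T^3$ launch a smooth solution of \eqref{mhd} for a short time, both forwards and backwards; this follows from the standard energy method (cf.~\cite{Schmidt}). Take such solutions with data $(\bar u,\bar B)(0)$ at $t=0$ and $(\bar u,\bar B)(1)$ at $t=1$. Glue them to $(\bar u,\bar B)$ with cutoffs in time, which equal $1$ within $\delta$ of the endpoints and vanish beyond $2\delta$. For small $\delta$, we obtain a smooth, divergence free, mean zero pair $(u_*,B_*)$ with three properties. It has the same endpoints as $(\bar u,\bar B)$. It is within $\eps/2$ of $(\bar u,\bar B)$ in $C_tH^{-1/2}_x$. It solves \eqref{mhd} for $t\notin[\delta,1-\delta]$.

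Define $p_*$ and a divergence free field $f$ by the Helmholtz decomposition, and define $g$, as follows:
\[
\partial_tu_*+\dv(u_*\otimes u_*-B_*\otimes B_*)+\nabla p_*=f,\qquad \partial_tB_*+\curl(B_*\times u_*)=g .
\]
Both $f$ and $g$ are divergence free, have zero mean, and vanish for $t\notin[\delta,1-\delta]$. Put
\[
S_*=u_*\otimes u_*-B_*\otimes B_*+p_*\Id-\Delta^{-1}(\nabla f+\nabla f^\top),\qquad E_*=B_*\times u_*+\Delta^{-1}\curl g .
\]
Then $z_*=(u_*,B_*,S_*,E_*)$ solves \eqref{lin}, and Lemma~\ref{lem:pot} gives $z_*=\LL\chi$. We multiply $\chi$ by a cutoff which is supported in $(0,1)\times\R^3$, has compact support, and equals $1$ near $[\delta/2,1-\delta/2]\times[0,2\pi]^3$. Let $\Lambda$ bound the Hessian of the result, which we still call $\chi$.

Let $\ell=\pi/L$, where $L$ is a large even integer and $3\ell<\delta/2$. The tiling \eqref{grid} is then $2\pi\Z^3$-periodic in space. Consider the finitely many tiles $TQ\subset[0,1]\times[0,2\pi]^3$ which meet $\{\delta\le t\le1-\delta\}$; here $T(y)=y_0+\ell y$. For each of them, apply Proposition~\ref{prop:smooth} to $\ell^{-2}\chi\circ T$, whose Hessian is bounded by $\Lambda$. Call the resulting perturbation $\tilde z_T$. Extend each $T_*\tilde z_T$ periodically in space, and set
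\[
z=(u,B,S,E)=z_*+\sum_TT_*\tilde z_T .
\]
This field solves \eqref{lin}. Almost everywhere on the tiles it lies in $K$. Almost everywhere off the tiles it has $e(z)=0$ and $R(z)=p_*\Id$. At each time, the two components of $(T_*\tilde z_T)^\flat$ are divergence free and compactly supported in $\R^3$, so they have zero integral. Thus $(u,B)$ is a weak solution of \eqref{mhd}. It belongs to $C_tH^\beta_x$ for all $\beta<1/2$, and it equals $(u_*,B_*)$ near $t=0$ and $t=1$.

To prove \eqref{close}, fix $t$. Each $(T_*\tilde z_T)^\flat(t)$ is supported in a grid cube of side $2\ell$, has zero integral, and has $L^2$ norm at most $C(\Lambda)\ell^{3/2}$. There are $L^3$ such cubes, and each carries at most two nonzero terms. Hence the sum is bounded by $C(\Lambda)$ in $L^2$. By duality and the Poincar\'e inequality on each cube, it is bounded by $C(\Lambda)\ell$ in $H^{-1}$. Interpolation gives
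\[
\norm{(u,B)(t)-(u_*,B_*)(t)}_{H^{-1/2}}\le C(\Lambda)\,\ell^{1/2}.
\]
Since $\Lambda$ does not depend on $L$, this is at most $\eps/2$ for $L$ large.

For the last assertion of the theorem, take $\bar u=\bar B=tV_+$ with $V_+=(\sin x_3,\cos x_3,0)$. We have $\curl V_+=V_+$ and $|V_+|=1$. So the three invariants vanish at $t=0$ and equal $(2\pi)^3$ at $t=1$. \qed

\begin{remark}\label{rem:more}
(a) Let $V_-=(\cos x_3,\sin x_3,0)$, so that $\curl V_-=-V_-$. For smooth $h(t)$, the field $\bar B=\frac{1+h}2V_++\frac{1-h}2V_-$ has magnetic helicity $(2\pi)^3h(t)$. By \eqref{close}, the magnetic helicity of our solutions can therefore approximate any continuous function uniformly on $[0,1]$.

(b) Let $0\ne\varphi\in C_c^\infty((0,1)\times\Omega)$, where $\Omega\subset(0,2\pi)^3$ is a ball. Put $b=\varphi(t,x)V_+(Nx)$ and $z_*=\LL(0,b,0,0)$. The magnetic helicity of $B_*$ is $N^3\int\varphi^2\,dx+O(N^2)$, which is not identically zero for $N$ large. Run the tiling argument on the tiles which meet $\supp\varphi$; elsewhere $z_*=0\in K$. For $L$ large this gives a solution in $\bigcap_{\beta<1/2}C_tH^\beta_x$, compactly supported in $(0,1)\times\Omega$, with non-constant magnetic helicity. Compactly supported examples at low regularity were anticipated in \cite{BBV}.
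\end{remark}

\appendix
\section{Proofs of the lemmas in Section~\ref{sec:algebra}}\label{app:geom}

\begin{proof}[Proof of Lemma~\ref{lem:geom}]
Expanding the definitions, we find for either sign that
\[
R(z\pm\dot z)=R(z)-w\otimes w+d\otimes d,\qquad e(z\pm\dot z)=e(z)-d\times w .
\]
Let $j=4$. Then $e(z)\cdot B=E\cdot B=0$, so there is a unit vector $n\perp B$ with $e(z)=|e(z)|n$. Complete it to a positively oriented orthonormal basis $(n_1,n_2,n)$. Take $d=n_1$ and $w=|e(z)|n_2$. Then $e(z\pm\dot z)=0$.

Let $j\le3$. If $R(z)=0$, take $w=d=0$ and any $n\perp B$. Otherwise, let $n_1$ be a unit eigenvector of $R(z)$ with eigenvalue $\theta\ne0$, and choose $n$ orthogonal to $B$ and $n_1$. Take $(w,d)=(\sqrt\theta\,n_1,0)$ if $\theta>0$, and $(w,d)=(0,\sqrt{-\theta}\,n_1)$ if $\theta<0$. The rank of $R$ drops by one, and $e$ remains zero. In all cases $|w|+|d|\le C(m)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pot}]
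Take $a=\Delta^{-1}u$ and $b=\Delta^{-1}B$. Then $z-\LL(a,b,0,0)=(0,0,S',E')$, with $\dv S'=0$ and $\curl E'=0$. The operator $\inc$ takes the curl in each index, so $\inc\inc S'=\Delta^2S'$. The mean free parts of $S'$ and $E'$ are therefore produced by $\Psi=\Delta^{-2}\inc S'$ and $c=\Delta^{-1}E'$, where $\Delta^{-1}$ annihilates constants. The means depend only on $t$. They are produced by quadratic polynomials in $x$ with smooth time-dependent coefficients, since for $v\in\R^3$
\[
\inc\big((x\times v)\otimes(x\times v)\big)=6\,v\otimes v,\qquad \nabla\dv(|x|^2v)=2v,
\]
and the matrices $v\otimes v$ span the symmetric matrices.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spline}]
The spatial parts of the $v_j$ are the vertices of two nondegenerate triangles, in the planes $x_3=0$ and $x_3=1$. No edge of one is parallel to an edge of the other. So no four of these points are coplanar, and any four of the $v_j$ form a basis of $\R^4$.

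(a) Up to sign there are at most twenty normals $\nu$, and they span $\R^4$. Each is orthogonal to a vector with $t$-component $1$, so the hyperplanes of $\Arr$ have finite speed. Each component of $\R^4\setminus\Arr$ is an intersection of slabs $\{k<\nu\cdot y<k+1\}$, one for each normal. Together with the $\Z^4$-periodicity of $\Arr$, this proves the first sentence.

Applying $v_j\cdot\nabla$ to the uniform measure on $[0,1]v_j$ gives $\delta_0-\delta_{v_j}$. So for $i\ne j$, the distribution $(v_i\cdot\nabla)(v_j\cdot\nabla)M$ is a linear combination of four integer translates of the convolution of the other four measures. That convolution is a multiple of the indicator function of a parallelepiped whose faces lie in $\Arr$. Each $v_i$ is a linear combination of the others, so these mixed derivatives span all second derivatives. This proves (a), and also that $M\in W^{2,\infty}$.

(b) The Fourier transform of $M$ is $\widehat M(\zeta)=\prod_j(1-e^{-i\zeta\cdot v_j})/(i\zeta\cdot v_j)$. By Poisson summation, the frequencies of $G$ are those $\zeta\in(0,0,0,\pi)+2\pi\Z^4$ for which $\widehat M(\zeta)\ne0$. For $j\le3$ we have $\zeta\cdot v_j\in2\pi\Z$, so these three numbers must vanish. As $v_1,v_2,v_3$ span $\{x_3=0\}$, the function $G$ depends only on $x_3$. Integrating over $(t,x_1,x_2)\in[0,1]^3$ gives $G=\frac14\sum_{l\in\Z}(-1)^l\psi(x_3-l)$, where $\psi=\one_{[0,1]}*\one_{[0,1]}*\one_{[0,1]}$. The function $\psi''$ takes the values $1,-2,1$ on the three unit intervals of $[0,3]$, and (b) follows.

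(c) For $k\in\Z^4\setminus\{0\}$, at least three of the integers $k\cdot v_j$ are nonzero. So $\widehat M$ and its gradient vanish at $2\pi k$. Poisson summation gives
\[
\sum_kM(y-k)=1,\qquad \sum_k(y-k)M(y-k)=\int y'M(y')\,dy'=\bar v .
\]
Hence $\mathcal S_h$ fixes affine functions. To estimate $D^i(f-\mathcal S_hf)$ at $y$, we may thus subtract from $f$ its first-order Taylor polynomial at $y$. Only a bounded number of terms of $\mathcal S_hf$ are nonzero near $y$, and their coefficients are now at most $Ch^2\norm{D^2f}_{L^\infty}$. This gives (c).
\end{proof}

\section{Conservation of magnetic helicity in $C_tH^{1/2}_x$}\label{app:cons}
For completeness we recall the argument behind the result of \cite{KL}. Let $(u,B)\in C([0,1];L^3)$ be a weak solution, and let the subscript $\ell$ denote mollification in space. Both terms of the induction equation are divergence free, so that equation holds against all test functions. Therefore $\partial_tB_\ell=-\curl(B\times u)_\ell$, and
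\[
\frac d{dt}\int_{\T^3}A_\ell\cdot B_\ell\,dx=-2\int_{\T^3}B_\ell\cdot(B\times u)_\ell\,dx .
\]
As $\ell\to0$ we have $B_\ell\to B$ in $C_tL^3_x$ and $(B\times u)_\ell\to B\times u$ in $C_tL^{3/2}_x$. The right side thus converges uniformly to $-2\int B\cdot(B\times u)\,dx=0$. Hence $\HH_{B,B}$ is constant. Since $H^{1/2}(\T^3)\subset L^3(\T^3)$, the range of exponents in Theorem~\ref{thm:main} cannot be enlarged.

\end{document}
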